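\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\usepackage[colorlinks]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sy}{\mathfrak{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Wg}{Wg}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dist}{dist}

\newtheorem{Th}{Theorem}
\newtheorem{cor}[Th]{Corollary}
\newtheorem{lem}[Th]{Lemma}
\newtheorem{propo}[Th]{Proposition}

\title[The ramp of Haar random Floquet circuits]{The ramp and the Thouless time of Haar random Floquet circuits at finite local dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $W$ be a two-layer circuit of independent Haar gates acting on $L$ sites of dimension $q$. The random matrix ramp $\E|\Tr W^t|^2\approx t$ is known for this model in the limit $q\to\infty$ with $L$ and $t$ fixed. We prove it, together with its analogue for all joint moments of traces, in the range
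$$C\log L\le t\le cq^2,$$
on any architecture of bounded degree. For the brickwork circuit on a ring and $t\le cq^2$, we prove the prediction of Garratt and Chalker that the spatial transfer matrix has exactly $t$ leading eigenvalues, exponentially close to $1$. If $q$ is at least a fixed power of $\log L$, the Thouless time is $\log L/\log(q/2)+O(1)$, and we compute the crossover function.
\end{abstract}

\maketitle

\section{Introduction}

A Haar-distributed unitary matrix $U$ of size $\mathcal N$ satisfies $\E|\Tr U^t|^2=t$ for $1\le t\le\mathcal N$. More generally, the traces of its powers have the same low order moments as independent Gaussian variables \cite{DS,DE}. A central prediction of many-body quantum chaos is that this linear \emph{ramp} also appears for generic \emph{local} evolutions, once $t$ exceeds a threshold called the Thouless time. The basic test case was introduced by Chan, De Luca and Chalker \cite{CDC1}. It has $L$ sites of dimension $q$ on a line or a ring, and $W$ is the product of two staggered layers of independent Haar gates on neighbouring sites. The quantity of interest is the spectral form factor
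$$K_L(t)=\E|\Tr W^t|^2 .$$

It is shown in \cite{CDC1} that $K_L(t)\to t$ as $q\to\infty$ with $L$ and $t$ fixed; see \cite{LG,BLY} for other architectures and observables in this limit. This order of limits hides the spatial structure, and in particular the Thouless time. A logarithmic Thouless time was found in \cite{CDC2} for a different, weakly coupled model, again at $q=\infty$, and there is a semiclassical derivation in \cite{KFB}. At finite $q$, Bertini, Kos and Prosen \cite{BKP1,BKP2} proved the ramp as $L\to\infty$ for dual-unitary circuits. Dual-unitarity is a non-generic condition, which Haar gates almost surely violate, and stability under perturbation is formulated as a hypothesis in \cite{RKPB}.

For Haar gates at finite $q$, Garratt and Chalker \cite{GC} proposed the following picture, supported by numerics at $q=2$. The form factor is generated by a transfer matrix acting in the space direction. This matrix has exactly $t$ leading eigenvalues, and they tend to $1$ as $t$ grows. Their distance to $1$ is the weight of a domain wall between two pairings of Feynman histories, and this leads to a Thouless time of order $\log L$. We know of no proof of these statements, or of the ramp for long chains in this model; see \cite{Chalker} for a recent survey.

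The obstacle is that the expansion of $K_L(t)$ in powers of $1/q$ contains terms of relative size $q^{-4}$ at every gate. Estimating the terms one by one is therefore useless once $L\gg q^4$. To reach $L$ exponential in $t$, one has to show that these terms cancel up to an order proportional to $t$, and to control the remainder uniformly in $L$.

We do this for all $t\le cq^2$, that is, up to a constant fraction of the dimension of a two-site gate. Theorem \ref{th:main} gives the moments of Haar traces for two-layer circuits on any graph of bounded degree, hence in any space dimension. Theorem \ref{th:ring} proves the picture of \cite{GC} in this range and computes the weight of the dominant domain wall. Corollary \ref{cor:thouless} then locates the Thouless time up to a bounded number of periods. These results cover systems of size exponential in $q^2$, so that $O(\log\log L)$ qubits per site suffice to produce the ramp. They say nothing about $t>cq^2$. In particular, the case $q=2$, the limit $t\to\infty$ at fixed $q$, and the Heisenberg time $t\sim q^L$ are not treated.

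Our starting point is the expansion of the Weingarten function in monotone words \cite{Novak,MN}. Benaych-Georges \cite{BG} used it in a degree $k$ growing with the dimension $n$: he bounded $\E|\Tr A^k|^2$ for a bi-unitarily invariant matrix $A$ and $k\lesssim n^{1/6}$ by counting permutations that almost commute with a long cycle. We need a count of this kind for a whole field of permutations, with a sharper entropy (Lemma \ref{lem:count}). The cancellation comes from a second observation (Lemma \ref{lem:idle}). The terms that leave one layer untouched at one time are the terms of a circuit in which that layer has been resampled, and the form factor of such a circuit is exactly $1$. This plays the role of the cancellation between encounter diagrams in periodic orbit theory \cite{MHBHA}. The two lemmas are combined by standard contour and renewal arguments.

\section{Main results}

Let $\Gamma$ be a finite, connected, simple bipartite graph with vertex set $V=A\sqcup B$ and all degrees in $[2,\Delta]$. Vertices are called \emph{gates}, and $A$ and $B$ are the two \emph{layers}. We write $G=|V|$ and let $L\ge G$ be the number of edges. Each edge carries a copy of $\C^q$. For $v\in V$, let $U_v$ be a Haar unitary matrix acting on the tensor product of the edges at $v$, the $U_v$ being independent. Set
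$$W_A=\bigotimes_{a\in A}U_a,\qquad W_B=\bigotimes_{b\in B}U_b,\qquad W=W_BW_A .$$
A cycle of even length $L\ge4$ gives the brickwork circuit on a ring. Another example is a discrete torus of any dimension, tiled by cubes of side $2$ in one layer and by their diagonal translates in the other.

For a partition $\lambda$ of $m$, let $P_\lambda=\prod_i\Tr W^{\lambda_i}$. Let $Z_\lambda=\prod_j j^{a_j}a_j!$, where $a_j$ is the number of parts equal to $j$. For a Haar matrix of size at least $m$, the analogue of $\E[P_\lambda\overline{P_\mu}]$ equals $\delta_{\lambda\mu}Z_\lambda$ \cite{DE}. If $\lambda$ and $\mu$ have different sizes, then $\E[P_\lambda\overline{P_\mu}]=0$, because the law of $W$ is invariant under multiplication by a phase.

\begin{Th}\label{th:main}
There is a constant $C$, depending only on $\Delta$, with the following property. Let $\lambda$ and $\mu$ be partitions of $m$ whose parts are all at least $\ell\ge2$, and suppose that $\theta:=Cm/q^2\le1$. Then
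\begin{equation}\label{eq:diag}
\left|\frac{\E|P_\lambda|^2}{Z_\lambda}-1\right|\le\exp\left(G\,\theta^{\min(\ell,G)/4}\right)-1,
\end{equation}
and, if $\lambda\ne\mu$,
\begin{equation}\label{eq:offdiag}
\left|\E[P_\lambda\overline{P_\mu}]\right|\le\sqrt{Z_\lambda Z_\mu}\;\theta^{G/4}.
\end{equation}
\end{Th}

In particular, as $G\to\infty$, we have $\E|\Tr W^t|^2=t(1+o(1))$ uniformly for $5\log_2G\le t\le q^2/(2C)$.

\begin{cor}\label{cor:gauss}
Fix $\Delta$, $k$ and $\eps>0$, and let $q\to\infty$. Let the graph $\Gamma$ and the times $2\le t_1<\dots<t_k\le q^{2-\eps}$ depend on $q$, with $G\le q^{\eps t_1/5}$. Then the variables $t_i^{-1/2}\Tr W^{t_i}$ converge jointly in law to independent standard complex Gaussian variables.
\end{cor}

\begin{proof}
For a fixed mixed moment, $m=O(q^{2-\eps})$, so $\theta\le q^{-9\eps/10}$ for large $q$. Hence $G\theta^{t_1/4}\le q^{-\eps t_1/40}\to0$. Also $G\theta^{G/4}\le(16\theta)^{G/4}\to0$. By Theorem \ref{th:main}, all mixed moments converge to the Gaussian ones.
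\end{proof}

We now turn to the ring.

\begin{Th}\label{th:ring}
There is an absolute constant $C$ with the following property. Let $t\ge2$, let $p$ be the smallest prime factor of $t$, and suppose that $\theta:=Ct/q^2\le1$. Then there are real numbers $\Lambda_\omega\in[1/2,2]$, indexed by the $t$-th roots of unity and depending only on $q$ and $t$, such that for every even $L\ge4$,
\begin{equation}\label{eq:transfer}
\Big|K_L(t)-\sum_{\omega}\Lambda_\omega^{L/2}\Big|\le t\,\theta^{L/4},
\end{equation}
and
\begin{equation}\label{eq:close}
|\Lambda_\omega-1|\le\theta^{\,t-t/p}.
\end{equation}
If moreover $t$ is even and $t^C\le q$, then
\begin{equation}\label{eq:sharp}
\Lambda_\omega=1+\omega^{t/2}\binom{t}{t/2}q^{-t}(1+\eps_\omega),\qquad|\eps_\omega|\le\frac{t^C}{q}.
\end{equation}
\end{Th}

Let $\mathcal T$ be any matrix such that $\Tr\mathcal T^{L/2}=K_L(t)$ for all even $L\ge4$, for instance the averaged transfer matrix of \cite{GC} across two sites. If $\theta<1/4$, then \eqref{eq:transfer} shows that $\mathcal T$ has exactly $t$ eigenvalues of modulus larger than $\sqrt\theta$, counted with multiplicity, namely the $\Lambda_\omega$. This follows by looking at the poles of $\sum_n\zeta^n\Tr\mathcal T^n$.

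\begin{cor}\label{cor:thouless}
There are absolute constants $c,C>0$ such that the following holds. Let $L,q\to\infty$ with $L$ even and $q\ge(\log L)^C$, and set $T=\log L/\log(q/2)$.
\begin{enumerate}
\item[(i)] $K_L(t)/t\to1$ uniformly over $T+1\le t\le cq^2$.
\item[(ii)] $K_L(t)/t\to\infty$ uniformly over even $t$ with $2\le t\le T-1$.
\item[(iii)] If $t\ge 2$ is even and $\frac L2\binom t{t/2}q^{-t}\to\xi\in(0,\infty)$, then $K_L(t)/t\to\cosh\xi$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $C_0\ge4$ be a constant as in Theorem \ref{th:ring}. Take $c=1/(4C_0)$ and $C=4C_0$, and put $t_*=q^{1/(2C_0)}$. Then $\theta\le1/4$, so the error in \eqref{eq:transfer} is $o(t)$. Moreover $T\le\log L\le\sqrt{t_*}$ for large $q$.

For $t\ge t_*$, \eqref{eq:close} gives $L|\Lambda_\omega-1|\le L2^{-t_*}\to0$. For odd $t\in[T+1,t_*]$, it gives $L|\Lambda_\omega-1|\le L\theta^{2t/3}\le Lq^{-t}\le2/q$ for large $q$. For even $t\le t_*$, \eqref{eq:sharp} gives $\frac L2\log\Lambda_\omega=\pm\xi_t(1+o(1))$, with each sign occurring $t/2$ times, where
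$$\xi_t=\frac L2\binom t{t/2}q^{-t},\qquad\frac{(q/2)^{T-t}}{2(t+1)}\le\xi_t\le(q/2)^{T-t}.$$
The three statements follow. In (iii), the hypothesis forces $t\le T+1$ eventually.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:main}

In the proofs, $C$ denotes a constant depending only on $\Delta$, whose value may change from line to line.

For $\pi\in\Sy_m$, let $|\pi|$ be $m$ minus the number of cycles of $\pi$. Then $\dist(\pi,\pi')=|\pi^{-1}\pi'|$ is a bi-invariant metric, and the support of $\pi$ has at most $2|\pi|$ points. A \emph{monotone word} $w$ of length $r$ is a sequence of transpositions $(s_1\,s_1'),\dots,(s_r\,s_r')$ with $s_i<s_i'$ and $s_1'\le\dots\le s_r'$. Its \emph{letters} are the $2r$ numbers $s_i,s_i'$, and its product is denoted by $\bar w$. Every $\pi$ is the product of a monotone word of length $|\pi|$ whose letters lie in the support of $\pi$.

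Fix $\gamma,\gamma'\in\Sy_m$ of cycle types $\lambda,\mu$, with $\gamma'=\gamma$ if $\lambda=\mu$. A \emph{diagram} $\cD$ assigns to each gate $v$ a permutation $\sigma_v\in\Sy_m$ and a monotone word $w_v$, whose length we call $r_v$. We put $\tau_v=\sigma_v\bar w_v$ and, for $a\in A$ and $b\in B$,
$$\alpha_a=\tau_a,\qquad\alpha_b=\sigma_b,\qquad\beta_a=\gamma'^{-1}\sigma_a\gamma,\qquad\beta_b=\tau_b .$$
The energies of a gate $v$ and of an edge $x=ab$ are
$$E_v=r_v\deg v,\qquad E_x=\dist(\alpha_a,\alpha_b)+\dist(\beta_a,\beta_b).$$
The family $(E_u)$, where $u$ runs over all gates and edges, is the \emph{profile} of $\cD$, and its sum $E$ is the \emph{energy}. For a complex variable $z$, set $\wt(\cD)=(-1)^{\sum_v r_v}z^E$. We claim that for $q^2\ge m$,
\begin{equation}\label{eq:expansion}
\E[P_\lambda\overline{P_\mu}]=\sum_{\cD}\wt(\cD)\qquad\text{at }z=1/q,
\end{equation}
with absolute convergence. To see this, write
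$$P_\lambda=\sum_{I,J}\prod_{s=1}^m(W_B)_{I_{\gamma s}J_s}(W_A)_{J_sI_s},$$
write $P_\mu$ in the same way with $\gamma'$ and indices $I',J'$, and apply Proposition \ref{prop:wg} to each gate. On the edge $x=ab$, the indices are constrained by
$$J_s=J'_{\tau_as}=J'_{\sigma_bs},\qquad I_{\gamma s}=I'_{\sigma_a\gamma s}=I'_{\gamma'\tau_bs}.$$
These equations have $q^{2m-E_x}$ solutions. The gate $v$ contributes $(-1)^{r_v}q^{-m\deg v-E_v}$. Since $\sum_v\deg v=2L$, we obtain \eqref{eq:expansion}.

The first lemma says that each unit of energy carries an entropy of only $\sqrt m$. It is the source of the range $m\le cq^2$.

\begin{lem}\label{lem:count}
If $\gamma$ has no fixed point, the number of diagrams with a given profile of energy $E$ is at most $Z_\mu(Cm)^{E/2}$.
\end{lem}

\begin{proof}
(i) \emph{Links and faces.} For each $s\in\{1,\dots,m\}$, we attach to each gate $v$ a \emph{rung} $(v,s)$, and to each edge $x=ab$ two \emph{wires} $(x,\alpha,s)$ and $(x,\beta,s)$. Rungs and wires are called \emph{links}. These three links are \emph{broken} if, respectively,
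$$\sigma_v(s)\ne\tau_v(s),\qquad\alpha_a(s)\ne\alpha_b(s),\qquad\beta_a(s)\ne\beta_b(s).$$
For $x=ab$, define two \emph{arcs}:
\begin{align*}
\operatorname{arc}(a,x,s)&=\{(x,\alpha,s),\ (b,s),\ (x,\beta,s)\},\\
\operatorname{arc}(b,x,s)&=\{(x,\beta,s),\ (a,\gamma s),\ (x,\alpha,\gamma s)\}.
\end{align*}
The three links of these arcs are broken exactly when the corresponding consecutive terms differ in the sequences
\begin{gather*}
\tau_a(s),\quad\sigma_b(s),\quad\tau_b(s),\quad\gamma'^{-1}\sigma_a(\gamma s),\\
\tau_b(s),\quad\gamma'^{-1}\sigma_a(\gamma s),\quad\gamma'^{-1}\tau_a(\gamma s),\quad\gamma'^{-1}\sigma_b(\gamma s),
\end{gather*}
respectively. In both cases, the sequence of $\operatorname{arc}(v,x,s)$ goes from $\tau_v(s)$ to $\gamma'^{-1}\sigma_v(\gamma s)$, whatever $x$ is.

The \emph{face} $[v,s]$ is the union of the $\deg v\ge2$ disjoint arcs $\operatorname{arc}(v,x,s)$. \emph{No face contains exactly one broken link.} Otherwise, one arc would show that $\tau_v(s)$ and $\gamma'^{-1}\sigma_v(\gamma s)$ differ, and another would show that they are equal.

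The wire $(x,\beta,s)$ lies in the faces $[a,s]$ and $[b,s]$, and the wire $(x,\alpha,s)$ lies in $[a,s]$ and $[b,\gamma^{-1}s]$. So the wires are the edges of a bipartite graph on the faces. This graph is simple, because $\Gamma$ is simple and $\gamma$ has no fixed point. A rung lies in at least two faces, all on the same side of the bipartition.

(ii) \emph{Clusters have mass at least $4$.} A wire has \emph{mass} $1$ if it is broken and $0$ otherwise. The mass of the rung $(v,s)$ is twice the number of occurrences of $s$ among the letters of $w_v$. The links attached to a gate or an edge $u$ then have total mass at most $2E_u$. Links of positive mass are called \emph{marked}. Every broken link is marked. A marked rung that is not broken has mass at least $4$, since a letter occurring exactly once in $w_v$ is moved by $\bar w_v$.

Two links are \emph{adjacent} if they lie in a common face, and a \emph{cluster} is a connected component of the set of marked links. A cluster containing an unbroken rung, or two rungs, has mass at least $4$. If it contains exactly one rung and this rung is broken, then two faces of the rung each contain a broken wire. These wires are distinct, so the mass is again at least $4$. If it contains no rung, its wires form a subgraph of a simple bipartite graph with no vertex of degree one. So there are at least four of them.

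(iii) \emph{Choosing the marked links.} Put $y_u=\min(1,E_u/m)$ and $\Pi=\prod_uy_u^{E_u/2}$, with $0^0=1$. For a link $e$ attached to $u$, put $y_e=y_u$. In each cluster choose a link maximizing $y_e$, and let $R$ be the set of chosen links. Since $y_e\le 1$, step (ii) gives
$$\prod_{e\in R}y_e\ \ge\prod_{e\text{ marked}}y_e^{\operatorname{mass}(e)/4}\ \ge\ \Pi .$$
On the other hand, the sum of $\prod_{e\in R}y_e$ over all sets $R$ of links is at most $\prod_u(1+y_u)^{2m}\le e^{2E}$. So there are at most $e^{2E}/\Pi$ possible sets $R$.

There are at most $2E$ marked links, and each is adjacent to at most $3\Delta^2$ links. Exploring outwards from $R$, we recover the set of marked links from at most $6\Delta^2E$ yes/no answers. Hence this set has at most $C^E/\Pi$ possible values.

(iv) \emph{Choosing the permutations.} Fix the marked links. There are at most $\binom{\nu+r-1}{r}\nu^r\le2^{\nu+r}\nu^r$ monotone words of length $r$ with letters in a given set of size $\nu$. The letters of $w_v$ form a known set of size at most $my_v$, and $r_v\le E_v/2$. So $w_v$ has at most $C^{E_v}(my_v)^{E_v/2}$ possible values.

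For $x=ab$, the permutations $\delta_x=\alpha_a^{-1}\alpha_b$ and $\delta_x'=\beta_a^{-1}\beta_b$ have known supports, of size at most $2my_x$, and $|\delta_x|+|\delta'_x|=E_x$. So there are at most $C^{E_x}(my_x)^{E_x/2}$ ways of specifying the shorter of the two, including which one it is. There are at most $C^{E_x}(my_x)^{E_x}$ ways of specifying both.

Since all degrees are at least $2$, the graph $\Gamma$ contains a cycle. Choose two edges $x_0\ne x_1$ on it with $E_{x_0}\le E_{x_1}$. We record all the words, both permutations at $x_0$, nothing at $x_1$, and the shorter permutation at every other edge. The number of possible records is at most $C^E\prod_u(my_u)^{E_u/2}=C^Em^{E/2}\Pi$.

Writing $x_0=ab$, the record determines
$$\sigma_a^{-1}\gamma'^{-1}\sigma_a\gamma=\bar w_a\,\delta_{x_0}\,\bar w_b\,(\delta'_{x_0})^{-1}.$$
This leaves at most $Z_\mu$ choices for $\sigma_a$, since $Z_\mu$ is the order of the centralizer of $\gamma'$. All the other $\sigma_v$ are then determined, because $\Gamma$ remains connected when $x_1$ is removed. Multiplying by the bound of step (iii) proves the lemma.
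\end{proof}

The second lemma provides the cancellation. A \emph{slot} is a pair $(A,s)$ or $(B,s)$, and we say that it belongs to the cycle of $\gamma$ containing $s$. It is \emph{idle} in a diagram if, for every gate $v$ of its layer, $\sigma_v(s)=s$ and $s$ is not a letter of $w_v$.

\begin{lem}\label{lem:idle}
Let $\gamma'=\gamma$. The sum of $\wt(\cD)$ over the diagrams having an idle slot in every cycle of $\gamma$ equals $1$, as a power series in $z$.
\end{lem}

\begin{proof}
Let $S$ be a set of slots meeting every cycle, and let $q^2\ge m$. The expression $P_\lambda$ contains one factor $W_A$ or $W_B$ for each slot. Replace the factor of each slot of $S$ by an independent copy, using a different copy for each slot, and call the result $\widetilde P$.

For such a copy $\widetilde W$ and a fixed unitary matrix $M$, we have
$$\E[\widetilde W_{ij}\overline{\widetilde W_{kl}}]=q^{-L}\delta_{ik}\delta_{jl},\qquad\text{hence}\qquad\E|\Tr(\widetilde WM)|^2=1 .$$
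Integrating first over one copy in each trace gives $\E|\widetilde P|^2=1$.

Now expand $\E|\widetilde P|^2$ as in \eqref{eq:expansion}. A resampled gate $v$ occurs once in $\widetilde P$. It is paired with its own conjugate and contributes $q^{-\deg v}$. The remaining occurrences of the gate are paired among themselves, and their Weingarten function is the sum over monotone words in the remaining times. So $\E|\widetilde P|^2$ is exactly the sum of $\wt(\cD)$, at $z=1/q$, over the diagrams in which all slots of $S$ are idle. This sum equals $1$ for all large $q$, hence as a power series.

Finally, the indicator that every cycle has an idle slot is
$$\prod_{i}\ \sum_{S_i\ne\emptyset}(-1)^{|S_i|+1}\,\mathbf 1\{\text{all slots of }S_i\text{ are idle}\},$$
where $S_i$ runs over the non-empty sets of slots of the $i$-th cycle. The sum in the statement is therefore $\prod_i\sum_{S_i\ne\emptyset}(-1)^{|S_i|+1}=1$.
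\end{proof}

We now decompose diagrams in space, following the usual contour method (see \cite{FV}). A gate $v$ is \emph{regular} if $r_v=0$ and if $E_x=r_{v'}=0$ for every edge $x=vv'$. In that case there is a permutation $g$, the \emph{label} of $v$, such that $\sigma_{v'}=\tau_{v'}=g$ for $v'=v$ and for all neighbours $v'$ of $v$. It satisfies $\gamma'g=g\gamma$.

The set $D$ of irregular gates depends only on the profile. Its connected components are the \emph{contours}. Each edge or gate of positive energy lies in exactly one contour $Q$, which defines the energy $E(Q)$. An edge of positive energy makes two gates irregular, and a gate $v$ of positive energy makes $\deg v+1\le2E_v$ gates irregular. Hence
\begin{equation}\label{eq:size}
|Q|\le2E(Q).
\end{equation}
A given gate belongs to at most $C^E$ connected sets of size at most $2E$, and the energy $E$ can be distributed over such a set in at most $C^E$ ways. Therefore
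\begin{equation}\label{eq:profiles}
\#\{\text{profiles of energy $E$ with a single contour, containing a given gate}\}\le C^E .
\end{equation}
Put $\eta=\sqrt m\,|z|$.

If $\lambda\ne\mu$, no gate is regular, so $V$ is the only contour and $E\ge G/2$. By Lemma \ref{lem:count} and \eqref{eq:profiles}, the sum \eqref{eq:expansion} is at most $Z_\mu\sum_{E\ge G/2}(C\eta)^E$ in absolute value. The same holds with $Z_\lambda$ by symmetry, and \eqref{eq:offdiag} follows.

From now on, $\gamma'=\gamma$. Let $\cZ$ be the centralizer of $\gamma$, which has order $Z_\lambda$. It acts freely on diagrams by $\sigma_v\mapsto g\sigma_v$, preserving profiles and weights. The diagrams of energy zero are the constant ones, with empty words and $\sigma_v=g\in\cZ$. An element $g\in\cZ\setminus\{\id\}$ moves every point of some cycle of $\gamma$. Thus distinct elements of $\cZ$ are at distance at least $\ell/2$.

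Let $N=\lceil\min(\ell,G)/2\rceil$, and call a contour \emph{small} if its energy is less than $N$. A small contour $Q$ is different from $V$, by \eqref{eq:size}. If $v\in Q$ has a regular neighbour of label $g$, then $\alpha_v=g$. Any two gates $v,v'\in Q$ are joined by a path in $Q$, so $\dist(\alpha_v,\alpha_{v'})\le E(Q)<\ell/2$. Hence all regular neighbours of $Q$ have the same label, which we call the label of $Q$.

A \emph{polymer} is a diagram with exactly one contour, this contour being small and of label $\id$. For $V'\subset V$, define
$$\Xi(V')=\sum_{\{\cD_1,\dots,\cD_j\}}\ \prod_i\wt(\cD_i).$$
The sum runs over the families of polymers, including the empty one, whose contours lie in $V'$ and are pairwise at graph distance at least $2$. Let $Q^+$ denote the set of gates at distance at most $1$ from a set $Q$.

A small contour $Q$ of label $g$ can be \emph{erased}, by setting $\sigma_v=g$ and emptying $w_v$ for all $v\in Q$. This removes the energy of $Q$ and leaves the rest of the profile unchanged. The erased data, multiplied by $g^{-1}$ and extended by $\id$, form a polymer. Conversely, a polymer with contour $Q$ can be inserted, after multiplication by the local label, into any diagram in which all gates of $Q^+$ are regular. Erasing all small contours, we obtain
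\begin{equation}\label{eq:polymer}
\sum_\cD\wt(\cD)=Z_\lambda\,\Xi(V)+\sideset{}{'}\sum_{\cD}\wt(\cD)\,\Xi(V\setminus D^+),
\end{equation}
where $\sum'$ runs over the diagrams with at least one contour and no small contour.

By Lemma \ref{lem:count} and the free action of $\cZ$, at most $(Cm)^{E/2}$ polymers have a given profile of energy $E$. By \eqref{eq:size} and \eqref{eq:profiles}, there is thus $\eta_0=\eta_0(\Delta)>0$ such that, for $\eta\le\eta_0$ and every gate $v$,
$$\sum_{\text{polymers with }Q\ni v}|\wt(\cD)|\,2^{|Q^+|}\le\sum_{E\ge1}(C\eta)^E\le\frac12 .$$
For $v\in V'$, we have
$$\Xi(V')=\Xi(V'\setminus\{v\})+\sum_{\text{polymers with }v\in Q\subset V'}\wt(\cD)\,\Xi(V'\setminus Q^+).$$
Dobrushin's induction on $|V'|$ \cite{Dob} now shows that $\Xi(V')\ne0$ and
\begin{equation}\label{eq:ratio}
\left|\frac{\Xi(V')}{\Xi(V'\setminus\{v\})}-1\right|\le\frac12 .
\end{equation}
Indeed, the induction hypothesis bounds $|\Xi(V'\setminus Q^+)/\Xi(V'\setminus\{v\})|$ by $2^{|Q^+|}$. It follows that $\log\Xi(V)$ is analytic in $z$ on the disc $\eta\le\eta_0$, and bounded there by $G$.

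We claim that $\Xi(V)=1+O(z^N)$. Consider a diagram of energy $E<N$. All its contours are small, and erasing them gives a constant diagram $g$. The terms of degree less than $N$ in $\Xi(V)$ come from the diagrams with $g=\id$. By \eqref{eq:size} there is a regular gate, and its label is $g$.
\begin{itemize}
\item If $g\ne\id$, then $\sigma_v=g$ at some gate of each layer. So some cycle of $\gamma$ has no idle slot.
\item If $g=\id$, the supports of the $\delta_x$ and the letters of the $w_v$ cover at most $2E<\ell$ points. Any other point $s$ is fixed by every $\alpha_v$, because $\Gamma$ is connected, and hence by every $\sigma_v$. So every cycle has an idle slot.
\end{itemize}
The claim therefore follows from Lemma \ref{lem:idle}. The Schwarz lemma then gives
\begin{equation}\label{eq:logXi}
|\log\Xi(V)|\le G(\eta/\eta_0)^N .
\end{equation}

It remains to bound $\sum'$. By \eqref{eq:ratio} and \eqref{eq:size}, $|\Xi(V\setminus D^+)|\le2^{|D^+|}|\Xi(V)|\le C^E|\Xi(V)|$. A profile is determined by its restrictions to its contours, and in $\sum'$ each of these has energy at least $N$. Lemma \ref{lem:count} and \eqref{eq:profiles} thus bound the absolute value of $\sum'$ by
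$$Z_\lambda|\Xi(V)|\left(\exp\Big(G\sum_{E\ge N}(C\eta)^E\Big)-1\right).$$
Combining this with \eqref{eq:expansion}, \eqref{eq:polymer} and \eqref{eq:logXi}, we get, for $\eta=\sqrt m/q$ small enough,
$$\left|\frac{\E|P_\lambda|^2}{Z_\lambda}-1\right|\le\exp\big(G(C\eta)^N\big)-1 .$$
Since $N\ge\min(\ell,G)/2$, this proves \eqref{eq:diag}.\hfill$\square$

\section{Proof of Theorem \ref{th:ring}}

Here $\Gamma$ is a cycle of length $L=2n$, and $m=t$. We identify $\{1,\dots,t\}$ with $\Z_t$ and take $\gamma'=\gamma:s\mapsto s+1$, so that $\cZ=\{\gamma^j:j\in\Z_t\}$. A gate $a\in A$ is \emph{flat} if $w_a$ is empty and $\sigma_a\in\cZ$.

An \emph{excursion} of length $k\ge1$ and type $j\in\Z_t$ is a diagram on a path $v_0,\dots,v_{2k}$, where $v_i\in A$ exactly for even $i$, with the following properties: the only flat gates are $v_0$ and $v_{2k}$, and $\sigma_{v_0}=\id$, $\sigma_{v_{2k}}=\gamma^j$. Its energy and weight are defined as before, with $E_v=2r_v$. We need three facts.

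First, call \emph{cell} a gate of $A$ together with the next edge and the next gate. In a cell of energy zero, both gates have empty words and carry the same element of $\cZ$. So each non-flat gate of $A$ begins a cell of positive energy, and
\begin{equation}\label{eq:length}
k\le E+1 .
\end{equation}
The only excursion of energy zero is the constant one of length $1$.

Second, both sequences $(\alpha_{v_i})$ and $(\beta_{v_i})$ go from $\id$ to $\gamma^j$. Hence
\begin{equation}\label{eq:wall}
E\ge2\big(t-\gcd(j,t)\big)+2\sum_vr_v .
\end{equation}
In particular, if $j\ne0$, then $E\ge E_*:=2(t-t/p)\ge t$.

Third, we have
\begin{equation}\label{eq:excursions}
\#\{\text{excursions of energy }E\}\le(C_1^2t)^{E/2}
\end{equation}
for an absolute constant $C_1\ge1$. Indeed, two excursions with the same length, type and profile can be glued along their endpoints. This gives a diagram of energy $2E$ on a cycle of length $4k$, with a prescribed profile and with $\sigma_{v_0}=\id$. By Lemma \ref{lem:count} and the free action of $\cZ$, there are at most $(Ct)^E$ such pairs, hence at most $(Ct)^{E/2}$ such excursions. By \eqref{eq:length}, there are at most $C^E$ choices of length and profile. Non-zero types occur only when $E\ge t$, in which case there are $t\le2^E$ types. This proves \eqref{eq:excursions}.

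In this section we put $\eta=C_1\sqrt t\,|z|$ and assume that $\eta\le1/100$. Define
$$F_j(\zeta)=\sum_{\text{excursions of type }j}\wt(\cD)\,\zeta^{k},\qquad\widehat F_\omega=\sum_{j\in\Z_t}\omega^jF_j .$$
Let $F$ be either $F_0$ or one of the $\widehat F_\omega$, and write $F(\zeta)=\zeta+f(\zeta)$. By \eqref{eq:length} and \eqref{eq:excursions}, $|f(\zeta)|\le\sum_{E\ge1}\eta^E\max(1,|\zeta|)^{E+1}$. With $\rho=1/(4\eta)\ge25$, this gives
$$|f(\zeta)|\le5\eta\quad\text{for }|\zeta|\le2,\qquad|f(\zeta)|\le\rho/3\quad\text{for }|\zeta|\le\rho .$$
By Rouch\'e's theorem, $1-F$ has exactly one zero $\zeta_F$ in the disc $|\zeta|\le\rho$. It is analytic in $z$ and satisfies $|\zeta_F-1|\le5\eta$.

Write $1-F(\zeta)=(1-\zeta/\zeta_F)\psi(\zeta)$. Then
$$\psi(\zeta)=\zeta_F\Big(1+\frac{\zeta_F-1+f(\zeta)}{\zeta-\zeta_F}\Big).$$
Hence $|\psi-1|\le1/2$ on the circle $|\zeta|=\rho$, and so in the whole disc. Cauchy's estimate for $\log\psi$ yields
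\begin{equation}\label{eq:renewal}
\left|[\zeta^n]\frac{\zeta F'(\zeta)}{1-F(\zeta)}-\zeta_F^{-n}\right|\le n\rho^{-n}\le(8\eta)^n .
\end{equation}
We write $\zeta_0$ for the zero associated with $F_0$, and $\hat\zeta_\omega$ for the zero associated with $\widehat F_\omega$. We set $\Lambda_\omega=1/\hat\zeta_\omega$ at $z=1/q$. Reversing excursions shows that $F_j=F_{-j}$. So $\widehat F_\omega$ has real coefficients at $z=1/q$, and $\Lambda_\omega$ is real by uniqueness of the zero.

Consider a diagram on the ring with at least one flat gate, and cut it at its flat gates. We obtain a cyclic sequence of excursions, each multiplied by an element of $\cZ$, with total length $n$ and total type $0$. If the excursion covering a fixed edge has length $k$, it can be positioned in $k$ ways, and it starts from one of $t$ labels. Since $\sum_\omega\omega^j=t\,\mathbf 1\{j=0\}$, these diagrams have total weight
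$$\sum_\omega\,[\zeta^n]\frac{\zeta\widehat F_\omega'(\zeta)}{1-\widehat F_\omega(\zeta)} .$$
A diagram without a flat gate has energy $E\ge n$, and there are at most $\binom{E+4n}{E}\le2^{5E}$ profiles of that energy. By Lemma \ref{lem:count}, these diagrams contribute at most $t\sum_{E\ge n}(C\eta)^E$. Together with \eqref{eq:expansion} and \eqref{eq:renewal}, this proves \eqref{eq:transfer}.

For the other two estimates, we associate with a diagram $2t$ functions of the gate, called \emph{lines}. They are indexed by $h\in\Z_{2t}$ and take values in $\Z_t$:
$$\phi_{2s}(v)=\alpha_v(s)-s,\qquad\phi_{2s+1}(v)=\beta_v(s)-s .$$
A \emph{jump} of a line is an edge at whose ends it takes different values. Jumps correspond to broken wires, so there are at most $2\sum_xE_x$ jumps in total.

Give the number $2s$ to the slot $(B,s)$, and the number $2s-1$ to the slot $(A,s)$. If slot $h$ has time $s$ and $v$ belongs to its layer, then
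\begin{equation}\label{eq:slot}
\phi_h(v)=\sigma_v(s)-s,\qquad\phi_{h+1}(v)=\tau_v(s)-s .
\end{equation}
We say that slot $h$ \emph{has a letter} if $s$ is a letter of $w_v$ for some such $v$. At most $\sum_vE_v$ slots have a letter. If slot $h$ has none, then $\phi_h=\phi_{h+1}$ on its layer.

\begin{lem}\label{lem:neutral}
We have $|\zeta_0-1|\le(100\eta)^{2t}$.
\end{lem}

\begin{proof}
Take the ring with $n=2t$, and a diagram of energy $E<2t$. Some cell has energy zero, so its two gates carry the same $g\in\cZ$. Excursions of non-zero type would occur at least twice, and would cost at least $2t$. So all excursions have type $0$, and all flat gates carry $g$.

If $g\ne\id$, no slot is idle. If $g=\id$, all lines vanish at the flat gates, so a non-zero line has at least two jumps. There are thus at most $\sum_xE_x$ non-zero lines. By \eqref{eq:slot}, slot $h$ is idle as soon as it has no letter and $\phi_h\equiv0$. So at most $E<2t$ slots are not idle, and an idle slot exists.

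Thus, among the diagrams of energy less than $2t$, those with an idle slot are exactly those made of excursions of type $0$ starting from $\id$. Lemma \ref{lem:idle} gives
$$[\zeta^n]\frac{\zeta F_0'(\zeta)}{1-F_0(\zeta)}=1+O(z^{2t}).$$
By \eqref{eq:renewal}, $\zeta_0^{-n}=1+O(z^{2t})$. Since $\zeta_0=1$ at $z=0$, it follows that $\zeta_0-1=O(z^{2t})$. The Schwarz lemma on the disc $\eta\le1/100$ completes the proof.
\end{proof}

By Cauchy's estimate, $F_0'=1+O(\eta)$ on the disc $|\zeta|\le3/2$. Subtracting the equations $\widehat F_\omega(\hat\zeta_\omega)=1$ and $F_0(\zeta_0)=1$, we get
\begin{equation}\label{eq:shift}
\hat\zeta_\omega-\zeta_0=-(1+O(\eta))\sum_{j\ne0}\omega^jF_j(\hat\zeta_\omega).
\end{equation}
By \eqref{eq:length}, \eqref{eq:wall} and \eqref{eq:excursions}, the sum is at most $\sum_{E\ge E_*}\eta^E2^{E+1}\le4(2\eta)^{E_*}$ in absolute value. Since $E_*<2t$, Lemma \ref{lem:neutral} now gives $|\Lambda_\omega-1|\le(C\eta)^{E_*}$, which proves \eqref{eq:close}.

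For even $t$, the cheapest domain wall has type $t/2$. It is a directed walk, like the walls computing the purity in \cite{CDC1}, but here the walk is closed in time.

\begin{lem}\label{lem:wall}
Let $t$ be even. There are exactly $\binom t{t/2}$ excursions of type $t/2$ and energy $t$, and all their words are empty. For $d\ge1$, there are at most $\binom t{t/2}t^{Cd}$ excursions of type $t/2$ and energy $t+d$.
\end{lem}

\begin{proof}
Consider an excursion of type $t/2$ and energy $t+d$. Each line goes from $0$ to $t/2$, so it has at least one jump. Call it \emph{simple} if it has exactly one. In that case, $\phi_h(v_i)$ equals $0$ for $i<H_h$ and $t/2$ for $i\ge H_h$, for some $H_h\in\{1,\dots,2k\}$.

There are at most $2t+2d$ jumps. So at most $2d$ lines are not simple, and they carry at most $4d$ jumps. By \eqref{eq:wall}, the words have at most $d$ letters in total. Simple lines obey two rules.
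\begin{enumerate}
\item[(a)] If lines $h$ and $h+t$ are simple, then $H_h=H_{h+t}$. Otherwise, one of the permutations $\alpha_{v_i}$, $\beta_{v_i}$ would send two points $s$ and $s+t/2$ to the same point.
\item[(b)] Let $I_h$ be the least integer $i\ge H_h$ with $i\equiv h+1\pmod2$. If lines $h$ and $h+1$ are simple and slot $h$ has no letter, then $H_{h+1}\in\{I_h-1,I_h\}$. Indeed, the two lines agree at all $v_i$ with $i\equiv h+1\pmod2$.
\end{enumerate}

Suppose that $d=0$. Then all lines are simple and all words are empty. By (a) and (b), the sequence $(I_h)$ is $t$-periodic, with $I_{h+1}=I_h\pm1$ and $H_{h+1}=\min(I_h,I_{h+1})$. So it determines the excursion.

Conversely, take such a walk, with $I_h\equiv h+1\pmod 2$. Let $\sigma_{v_i}=\tau_{v_i}$ exchange $s$ and $s+t/2$ when $I_h\le i$, and fix them otherwise, where $h$ is the slot of time $s$ in the layer of $v_i$. Each of the $t/2$ transpositions enters once in the sequence $(\alpha_{v_i})$ and once in $(\beta_{v_i})$, so the energy is $t$. The result is an excursion of length $k$ exactly when the minimum and the maximum of $I_h$ over odd $h$ are $2$ and $2k$. The first condition fixes the position of the walk, and the second fixes $k$. So the excursions correspond to the $\binom t{t/2}$ sequences of $t$ steps $\pm1$ with sum zero.

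Suppose now that $1\le d\le t$, so that $k\le2t+1$. There are at most $t^{Cd}$ choices for $k$, the words, and the non-simple lines with their jumps and values. We then choose $H_h$ for the simple lines, in the order $h=0,\dots,2t-1$. For $h<t$, rule (b) leaves two choices, except for at most $3d+1$ values of $h$. For $h\ge t$, rule (a) leaves one choice, except for at most $2d$ values of $h$. Each exception leaves at most $2k$ choices. The lines and the words determine the excursion, so there are at most $2^tt^{Cd}$ excursions. We conclude using $2^t\le(t+1)\binom t{t/2}$.

Finally, for $d>t$, the bound follows directly from \eqref{eq:excursions}.
\end{proof}

Let $t$ be even and $z=1/q$, with $q$ larger than a sufficiently high fixed power of $t$. By \eqref{eq:length} and $|\hat\zeta_\omega-1|\le5\eta$, an excursion of energy $t+d$ satisfies $|\hat\zeta_\omega|^k\le2^{d+1}$. If $d=0$, it satisfies $\hat\zeta_\omega^k=1+O(t\eta)$. Lemma \ref{lem:wall} then gives
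$$F_{t/2}(\hat\zeta_\omega)=\binom t{t/2}q^{-t}\big(1+O(t^C/q)\big).$$
Types other than $0$ and $t/2$ exist only for $t\ge4$, and they have energy at least $4t/3$ by \eqref{eq:wall}. Their contribution to \eqref{eq:shift} is therefore
$$O\big((2\eta)^{4t/3}\big)=O\big(q^{-t}(Ct^2/q)^{t/3}\big)=O(q^{-t}t^2/q).$$
By Lemma \ref{lem:neutral}, $|\zeta_0-1|\le q^{-t}(Ct/q)^t$. Inserting these estimates into \eqref{eq:shift}, we obtain
$$\hat\zeta_\omega=1-\omega^{t/2}\binom t{t/2}q^{-t}\big(1+O(t^C/q)\big).$$
Since $\binom t{t/2}q^{-t}\le4q^{-2}$, taking the inverse and enlarging $C$ proves \eqref{eq:sharp}.\hfill$\square$

\section{Appendix: the Weingarten formula}

The first identity below is \cite[Cor.~2.4]{CS}. The second comes from the factorization of the Weingarten function in terms of Jucys--Murphy elements \cite{Novak,MN}.

\begin{propo}\label{prop:wg}
Let $U$ be Haar-distributed on the unitary group of size $\mathcal N\ge m$. Then
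$$\E\prod_{s=1}^mU_{j_si_s}\overline{U_{j'_si'_s}}=\sum_{\sigma,\tau\in\Sy_m}\Wg(\sigma^{-1}\tau)\prod_{s=1}^m\mathbf 1\{i_s=i'_{\sigma(s)},\ j_s=j'_{\tau(s)}\},$$
where
$$\Wg(\pi)=\mathcal N^{-m}\sum_{r\ge0}(-\mathcal N)^{-r}\,\#\{\text{monotone words $w$ of length $r$ with }\bar w=\pi\}.$$
\end{propo}

The series converges absolutely, because the generating function of all monotone words, evaluated at $1/\mathcal N$, is $\prod_{k<m}(1-k/\mathcal N)^{-1}$.

\end{document}
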